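\documentclass{amsart}

\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}

\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}

\def\mr{\mathbb{R}}
\def\mz{\mathbb{Z}}
\def\mc{\mathbb{C}}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Holomorphic Dehn surgery and complex structures]{Holomorphic Dehn surgery and complex structures on products with $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We introduce complex thickenings of $3$-manifolds and show that Dehn surgery along great circles of $S^3$ can be performed on them by birational changes of coordinates. From four such surgeries and a quotient we obtain a complex structure on $S^3\times F$, where $F$ is a $4$-torus bundle over the circle, in which the product of the figure-eight knot with $F$ is a complex hypersurface. We deduce that $Y\times F$ is a compact complex fourfold for every closed orientable $3$-manifold $Y$.
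\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Whether an almost complex manifold must be complex is a question whose answer depends on compactness. For open manifolds of dimension at most $6$ it was answered positively in the seventies by Gromov, Landweber and Adachi (see \cite{La} and the account in \cite{QT}). Costantino \cite{Co} gave a direct proof for $4$-dimensional handlebodies by means of branched shadows, and Qian and Tang \cite{QT} have recently settled the case of open manifolds of every dimension. For closed $4$-manifolds the answer is negative \cite{VdV}. Yau \cite[Problem 52]{Ya} asked for a proof that it is positive for closed manifolds of dimension at least $6$. Among the recent advances on his problem are the complex structures on $S^6$ (Alp\"oge, see \cite{En}) and on $T^2\times S^4$ (Gao, Tang and Yan \cite{GTY}).

The boundaries of $4$-dimensional handlebodies, that is all the closed orientable $3$-manifolds, provide a natural test for Yau's problem. Such a manifold $Y$ is parallelizable, so $Y\times F$ is almost complex whenever $F$ is parallelizable and of odd dimension. The classical complex structures on these products rely on a homogeneous geometry of $Y$. For $Y=S^3$ one has the Hopf and Calabi-Eckmann manifolds \cite{CE}. If $Y$ is hyperbolic then $Y\times SO(3)$ is a quotient of $PSL_2(\mc)$. If $Y$ has constant curvature then $Y\times S^1\times S^2$ is a twistor space \cite{AHS}.

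In this paper we find one factor of dimension $5$ which works for all $Y$. Fix a matrix $B\in SL_2(\mz)$ of trace greater than $2$, and let $F$ be the $T^4$-bundle over the circle with monodromy $B\oplus B$. We first show how to perform certain Dehn surgeries on $S^3$ while keeping a complex structure on the product with $F$. This leads to Theorem \ref{teo:eight}, which implies the following:

\begin{teo}\label{teo:intro}
The manifold $S^3\times F$ has a complex structure in which $K\times F$ is a complex hypersurface, where $K\subset S^3$ is the figure-eight knot.
\end{teo}

A complex structure can be pulled back through a covering branched along a smooth complex hypersurface. Every closed orientable $3$-manifold is a covering of $S^3$ branched over $K$, by a theorem of Hilden, Lozano and Montesinos \cite{HLM}. We thus obtain our main result:

\begin{teo}\label{mainteo}
For every closed orientable $3$-manifold $Y$, the smooth manifold $Y\times F$ admits a complex structure.
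\end{teo}

No assumption is made on the prime or torus decomposition of $Y$, and the product is not modified by blow-ups, connected sums or finite covers. In particular the construction preserves asphericity:

\begin{cor}\label{cor:aspherical}
Every closed orientable aspherical $3$-manifold is a smooth direct factor of a compact aspherical complex manifold of complex dimension $4$.
\end{cor}

Theorem \ref{mainteo} solves Yau's problem for one family of $8$-manifolds; it does not solve it in general. The factor must have odd dimension and cannot be a circle (Remark \ref{rem:circle}), so the only smaller dimension which could occur is $3$. We do not know whether it does.

Our local models are of the kind used by Inoue \cite{In} to construct his surfaces. Threefolds covered by $(\mc^2-\mr^2)\times\mc$, which is the shape of our hypersurfaces, appear in the work of Nakamura \cite{Na} and Hasegawa \cite{Ha}. The relation between links of great circles and two-bridge knots was studied by Walsh \cite{Wa}, and the notion of universal link is due to Thurston. The new ingredients are the surgery of Section \ref{sec:surgery} and the configuration of circles of Subsection \ref{sub:eight}.

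\section{Complex thickenings of $3$-manifolds}\label{sec:thick}

In this section we describe $F$ as a solvmanifold and define the objects we shall cut and paste. All manifolds are smooth and all closed $3$-manifolds are connected. We denote by $D_\delta\subset\mc$ the open disc of radius $\delta$.

Let $G$ be the Lie group $\mr^2\times\mc\times\mr$ with product
$$(x,\xi,s)\,(x',\xi',s')=(x+e^{s}x',\ \xi+e^{-s}\xi',\ s+s').$$
Let $\lambda>1$ and $\lambda^{-1}$ be the eigenvalues of $B$. Choose non-zero linear forms $\alpha,\beta:\mr^2\to\mr$ such that $\alpha\circ B=\lambda\alpha$ and $\beta\circ B=\lambda^{-1}\beta$. Since $\alpha$ and $\beta$ are independent, the map
$$(m,m')\longmapsto\big((\alpha(m),\alpha(m')),\ \beta(m)+i\beta(m')\big)$$
sends $\mz^2\times\mz^2$ onto a lattice $\Gamma$ of the normal subgroup $\mr^2\times\mc$ of $G$. Conjugation by $(0,0,\log\lambda)$ preserves $\Gamma$ and acts on it as $B\oplus B$. Hence $\Gamma$ and $(0,0,\log\lambda)$ generate a discrete subgroup $\Lambda$ of $G$, and
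$$\Lambda\backslash G\cong F.$$

\begin{defi}[Complex thickening]
A \emph{complex thickening} of a $3$-manifold $Y$ is a smooth principal $G$-bundle $\pi:Z\to Y$, with $G$ acting on the left, together with a $G$-invariant complex structure on $Z$. An isomorphism of complex thickenings is a $G$-equivariant biholomorphism.
\end{defi}

\begin{lemma}\label{lem:product}
If $\pi:Z\to Y$ is a complex thickening, then $\Lambda\backslash Z$ is a complex manifold which is diffeomorphic to $Y\times F$ by a map commuting with the projections to $Y$.
\end{lemma}
\begin{proof}
The group $G$ is contractible, so $\pi$ has a smooth section and $Z$ is equivariantly diffeomorphic to $Y\times G$. Therefore $\Lambda$ acts freely and properly discontinuously on $Z$ with quotient $Y\times F$, and it acts by biholomorphisms.
\end{proof}

All our thickenings are assembled from two kinds of blocks. Both are open subsets of $\mc^2\times\mc\times\mc$. We denote the first coordinate by $w\in\mc^2$ and always write
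$$p=\im w\in\mr^2.$$

{\bf The thickening of the sphere.} We regard $S^3$ as the space of rays $[p,v]$ of the real vector space $\mr^2\times\mc$. Let
$$Z_S=\{(w,z,v)\ |\ (p,v)\neq 0\},\qquad \pi(w,z,v)=[p,v],$$
and let $G$ act on $Z_S$ by the complex affine maps
$$(x,\xi,s)\cdot(w,z,v)=(e^sw+x,\ e^{-s}z+\xi,\ e^sv).$$
Every point of $Z_S$ can be written in a unique way as $g\cdot(ip,0,v)$ with $g\in G$ and $|p|^2+|v|^2=1$, and this decomposition is smooth. Hence $Z_S$ is a complex thickening of $S^3$.

{\bf The thickenings of the solid torus.} For $a\in\mr$ let
$$Z(a)=\{(w,z,y)\ |\ p\neq 0\},\qquad \pi(w,z,y)=\Big(\frac{p}{|p|},\ \frac{y}{|p|^a}\Big)\in S^1\times\mc,$$
and let $G$ act on $Z(a)$ by
$$(x,\xi,s)\cdot(w,z,y)=(e^sw+x,\ e^{-s}z+\xi,\ e^{as}y).$$
Every point of $Z(a)$ can be written in a unique way as $g\cdot(i\sigma,0,y)$ with $\sigma\in S^1\subset\mr^2$, so $Z(a)$ is a complex thickening of $S^1\times\mc$.

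\begin{defi}
Let $Z\to Y$ be a complex thickening. A knot $K\subset Y$ is \emph{holomorphic of weight $a$} if, for some $\delta>0$, the restriction of $Z$ to a neighborhood of $K$ is isomorphic to the restriction of $Z(a)$ to $S^1\times D_\delta$, with $K$ corresponding to $S^1\times\{0\}$.
\end{defi}

The preimage of a holomorphic knot has local equation $y=0$. So, for the complex structure of Lemma \ref{lem:product}, $K\times F$ is a smooth complex hypersurface of $Y\times F$.

The first example is the great circle
$$A=\{v=0\}\subset S^3,$$
which we call the \emph{axis}. It is holomorphic of weight $1$ for $Z_S$, because the open subset $\{p\neq0\}$ of $Z_S$ is $Z(1)$.

\section{Great circles and holomorphic surgery}\label{sec:surgery}

Each real linear map $C:\mc\to\mr^2$ defines a great circle disjoint from the axis:
$$K_C=\{[p,v]\in S^3\ |\ p=C(v)\}.$$
Two circles $K_C$ and $K_{C'}$ are disjoint if and only if $C-C'$ is invertible.

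The preimage of $K_C$ in $Z_S$ is not a complex submanifold. We can nevertheless remove it and fill in the hole in a different way, thanks to two observations. The first is that every $C$ is the imaginary part of a complex linear map:
$$C(v)=\im(cv),\qquad\text{where } c=C(i)+iC(1)\in\mc^2.$$
The second is that inverting the last coordinate changes its weight from $1$ to $-1$.

\begin{lemma}\label{lem:birational}
The birational map
$$\Phi_C(w,z,v)=\Big(w-cv,\ z,\ \frac1v\Big)$$
is an isomorphism from the restriction of $Z_S$ to $S^3-(A\cup K_C)$ onto the restriction of $Z(-1)$ to $S^1\times(\mc-\{0\})$.
\end{lemma}
\begin{proof}
The source is defined by the conditions $v\neq0$ and $\im(w-cv)\neq0$. The target is defined by $y\neq 0$ and $\im w\neq 0$. Hence $\Phi_C$ is a biholomorphism between them, with inverse $(w,z,y)\mapsto(w+c/y,z,1/y)$. For $g=(x,\xi,s)$ we have
$$\Phi_C\big(g\cdot(w,z,v)\big)=\Big(e^s(w-cv)+x,\ e^{-s}z+\xi,\ \frac{e^{-s}}{v}\Big)=g\cdot\Phi_C(w,z,v),$$
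where the last action is that of $Z(-1)$.
\end{proof}

\begin{prop}[Holomorphic surgery]\label{prop:surgery}
Let $L$ be a union of finitely many pairwise disjoint circles of the form $K_C$. Let $Y_L$ be the closed $3$-manifold obtained from $S^3$ by $0$-framed Dehn surgery on each component of $L$. Then the restriction of $Z_S$ to $S^3-L$ extends to a complex thickening $Z_L$ of $Y_L$.
\end{prop}
\begin{proof}
For each component $K_C$ of $L$ set
$$N_C=\{[p,v]\ |\ |p-C(v)|<\delta|v|\}.$$
We choose $\delta>0$ so small that these tubular neighborhoods have pairwise disjoint closures. They do not meet the axis. On $N_C$ we use the coordinates
$$\omega=\frac{v}{|v|}\in S^1,\qquad q=\frac{p-C(v)}{|v|}\in\mr^2,\quad |q|<\delta,$$
in which $K_C=\{q=0\}$. The projection of $Z(-1)$ is $(w,z,y)\mapsto(p/|p|,|p|y)$. Therefore $\Phi_C$ covers the diffeomorphism
$$\phi_C:N_C-K_C\longrightarrow S^1\times(D_\delta-\{0\}),\qquad \phi_C(\omega,q)=\Big(\frac{q}{|q|},\ |q|\,\overline{\omega}\Big).$$
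This map preserves the radial coordinate and exchanges the two angular ones, up to a sign. Gluing a copy of $S^1\times D_\delta$ to $S^3-L$ by each $\phi_C$ thus produces a closed Hausdorff manifold, obtained by Dehn surgery on $L$.

The meridian of the new solid torus is a curve $\{q=q_0\}$, which is a longitude of $K_C$. It bounds in $S^3$ the disc
$$\{[C(v)+q_0,\ v]\ |\ |v|\leq1\},$$
and this disc misses $K_C$. So the longitude has linking number zero with $K_C$, and the glued manifold is $Y_L$.

Now glue, by each $\Phi_C$, a copy of the restriction of $Z(-1)$ to $S^1\times D_\delta$ to the restriction of $Z_S$ to $S^3-L$. By Lemma \ref{lem:birational} the gluing maps are equivariant, so the result is a principal $G$-bundle $Z_L$ over $Y_L$; in particular it is Hausdorff. They are also holomorphic, so $Z_L$ has a $G$-invariant complex structure.
\end{proof}

We will need a symmetric version of this construction. The map
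$$\iota(w,z,v)=(w,z,-v)$$
is an automorphism of the thickening $Z_S$. It covers the half-turn $[p,v]\mapsto[p,-v]$ around the axis, which we also denote by $\iota$, and which sends $K_C$ to $K_{-C}$.

\begin{lemma}\label{lem:symmetric}
Suppose that $\iota(L)=L$ and that no component of $L$ is preserved by $\iota$. Then $\iota$ extends to an involution of the thickening $Z_L$. The fixed set of the induced involution of $Y_L$ is the axis.
\end{lemma}
\begin{proof}
We have $\Phi_{-C}(\iota(w,z,v))=(w-cv,z,-1/v)$, that is
$$\Phi_{-C}\circ\iota\circ\Phi_C^{-1}(w,z,y)=(w,z,-y).$$
This formula extends across $y=0$ to an isomorphism from the block glued in place of $K_C$ to the block glued in place of $K_{-C}$. These blocks are distinct, so the extension has no new fixed point.
\end{proof}

\section{Branched coverings and complex structures}

\subsection{Quotients and branched coverings of thickenings}
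We show here that a thickening can be pushed down and pulled back along coverings branched over a holomorphic knot. Both operations are modelled on the maps
\begin{equation}\label{eq:power}
Z(a)\longrightarrow Z(ka),\qquad (w,z,y)\longmapsto(w,z,y^k),\qquad k\geq 1.
\end{equation}
The map (\ref{eq:power}) is holomorphic and $G$-equivariant. It covers the map $(\sigma,\eta)\mapsto(\sigma,\eta^k)$ of $S^1\times\mc$, and it is a local biholomorphism where $y\neq0$.

\begin{lemma}\label{lem:quotient}
In the situation of Lemma \ref{lem:symmetric}, $Z_L/\iota$ is a complex thickening of the closed $3$-manifold $Y_L/\iota$, and the image of the axis is a holomorphic knot of weight $2$.
\end{lemma}
\begin{proof}
On $Y_L-A$ the involution is free, so the thickening descends to the quotient. Over an invariant tube around $A$, the thickening is a restriction of $Z(1)$ and $\iota$ is $y\mapsto-y$. The map (\ref{eq:power}) with $a=1$ and $k=2$ identifies the quotient with a restriction of $Z(2)$. Away from $y=0$ the two complex structures agree, since (\ref{eq:power}) is a local biholomorphism there.
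\end{proof}

Recall that a map $f:Y'\to Y$ between closed $3$-manifolds is a \emph{covering branched over a knot} $K$ if it is the completion of a finite unbranched covering of $Y-K$. Explicitly, let $S^1\times D_\delta$ be a tube around $K$ and $I\subset S^1$ an open arc. Then each component of $f^{-1}(I\times D_\delta)$ is identified with $I\times D_{\delta^{1/k}}$, for some $k\geq1$, in such a way that $f(\sigma,\eta)=(\sigma,\eta^k)$.

\begin{lemma}\label{lem:cover}
Let $Z\to Y$ be a complex thickening of a closed $3$-manifold, and let $f:Y'\to Y$ be a covering branched over a holomorphic knot $K$. Then $Y'$ has a complex thickening $Z'$ with a holomorphic $G$-equivariant map onto $Z$.
\end{lemma}
\begin{proof}
Let $Z'=f^*Z$, which is a topological principal $G$-bundle over $Y'$. Over $Y'-f^{-1}(K)$ the natural map $Z'\to Z$ is a local homeomorphism, and we pull back the complex structure.

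Let $a$ be the weight of $K$, and identify $Z$ with $Z(a)$ over a tube $S^1\times D_\delta$ around $K$. Consider a component $I\times D_{\delta^{1/k}}$ of $f^{-1}(I\times D_\delta)$ as above. The map $Z(a/k)\to Z(a)$ given by (\ref{eq:power}) is equivariant and covers $f$. Hence it identifies the restrictions of $Z(a/k)$ and of $Z'$ to this component. We take these identifications as holomorphic charts.

Where $y\neq0$ they are compatible with the complex structure already defined. On the overlap of two of them near $y=0$, the coordinates $w$ and $z$ agree and the coordinates $y$ differ by a locally constant $k$-th root of unity. So $Z'$ is a complex manifold and $G$ acts on it by biholomorphisms.

The same charts define a smooth structure on $Y'$ for which $Z'\to Y'$ is a smooth principal bundle. The smooth structure of a $3$-manifold is unique up to diffeomorphism, and the lemma follows.
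\end{proof}

\subsection{The figure-eight knot}\label{sub:eight}
We use the following two classical facts.

\begin{enumerate}
\item[(a)] (Lickorish \cite{Li}.) Let $\gamma$ be a simple closed curve on an orientable surface $S$ in an orientable $3$-manifold. Dehn surgery on $\gamma$, with a framing which differs by $\pm1$ from the one induced by $S$, amounts to cutting along $S$ and regluing by a Dehn twist along $\gamma$. The identification is supported in an arbitrarily small neighborhood of $\gamma$.
\item[(b)] (Seifert and Schubert, see \cite[Chapter 12]{BZ}.) The union of two trivial $2$-string tangles, glued by any diffeomorphism of their marked boundary spheres, is $S^3$ with a two-bridge link $\mathfrak b(n,l)$. The double covering branched over it is the lens space $L(n,l)$. The only such link whose double covering is homeomorphic to $L(5,2)$ is the figure-eight knot.
\end{enumerate}

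\begin{teo}\label{teo:eight}
There is a complex thickening of $S^3$ for which the figure-eight knot is holomorphic.
\end{teo}
\begin{proof}
Write $p=(p_1,p_2)$ and $v=v_1+iv_2$, and set
$$C_1(v)=\Big(2v_2,\ -\frac{v_1}{2}\Big),\qquad C_2(v)=\Big(\frac{v_2}{2},\ 2v_1\Big).$$
The maps $C_1$, $C_2$ and $C_1\pm C_2$ are invertible, so the four circles $K_{\pm C_1}$ and $K_{\pm C_2}$ are pairwise disjoint. Their union $L$ satisfies the hypotheses of Lemma \ref{lem:symmetric}. By Lemma \ref{lem:quotient}, the manifold $Y_L/\iota$ has a complex thickening for which the image $K$ of the axis is holomorphic. It remains to identify the pair $(Y_L/\iota,K)$, which we do in three steps.

{\bf Step 1: the position of the circles.} Introduce on $\mr^2\times\mc$ the auxiliary coordinates
$$\zeta_1=p_1+iv_1,\qquad \zeta_2=p_2+iv_2.$$
They serve only to describe the topology. In these coordinates $\iota$ is complex conjugation, the axis is the real circle, and
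$$K_{\pm C_1}=\Big\{\zeta_2=\pm\frac i2\,\zeta_1\Big\},\qquad K_{\pm C_2}=\Big\{\zeta_1=\pm\frac i2\,\overline{\zeta}_2\Big\}.$$

For $0<r<\infty$ let $T_r\subset S^3$ be the torus $\{|\zeta_2|=r|\zeta_1|\}$. It has angular coordinates $\theta_j=\arg\zeta_j$, and we denote by $e_j\in H_1(T_r;\mz)$ the class of the $\theta_j$-circle. The torus $T_1$ splits $S^3$ into two solid tori:
$$V_1=\{|\zeta_2|\leq|\zeta_1|\}\ \text{ with meridian } e_2,\qquad V_2=\{|\zeta_1|\leq|\zeta_2|\}\ \text{ with meridian } e_1.$$
The circles $K_{\pm C_1}$ are the parallel curves $\theta_2-\theta_1=\pm\frac\pi2$ on $T_{1/2}\subset V_1$, of class $e_1+e_2$. The circles $K_{\pm C_2}$ are the parallel curves $\theta_1+\theta_2=\pm\frac\pi2$ on $T_2\subset V_2$, of class $e_1-e_2$.

Two parallel curves of class $e_1\pm e_2$ have linking number of absolute value $1$. So, for each of the four circles, the $0$-framing differs by $\pm1$ from the framing induced by the torus.

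{\bf Step 2: $Y_L$ is the lens space $L(5,2)$.} By fact (a), the surgery on $K_{C_1}$ alone turns $V_1$ into a solid torus whose meridian is $e_2+\epsilon(e_1+e_2)$, for some sign $\epsilon$.

To find $\epsilon$, note that the circles $\{\zeta_2=it\zeta_1\}$, $0\leq t\leq\frac12$, give an isotopy in $V_1$ from the core of $V_1$ to $K_{C_1}$. The $0$-framed longitude of the core is $e_1$, so the new meridian is $\pm e_1$. Hence $\epsilon=-1$.

The rotations of the coordinate $\zeta_2$ preserve all the tori $T_r$ and move $K_{C_1}$ to $K_{-C_1}$. Therefore the surgery on $K_{-C_1}$ is a Dehn twist of the same sign. The two surgeries together turn $V_1$ into a solid torus with meridian $e_2-2(e_1+e_2)$, that is, up to sign,
$$m_1=2e_1+e_2.$$

The same argument applies in $V_2$. One surgery changes the meridian $e_1$ into $e_1-(e_1-e_2)=e_2$, and the two surgeries change it into
$$m_2=e_1-2(e_1-e_2)=-e_1+2e_2.$$
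The classes $m_1$ and $\ell=-e_1$ form a basis of $H_1(T_1;\mz)$, and $m_2=5\ell+2m_1$. Thus $Y_L\cong L(5,2)$.

{\bf Step 3: the quotient.} On each $T_r$ the involution is $(\theta_1,\theta_2)\mapsto(-\theta_1,-\theta_2)$. Hence $T_r/\iota$ is a sphere with four marked points, which are the images of $T_r\cap A$.

On each of the two solid tori bounded by $T_r$, the involution has the form $(\theta,\eta)\mapsto(-\theta,\overline\eta)$ on $S^1\times D^2$. The quotient is a ball, in which the image of the axis is a trivial $2$-string tangle. The region of $S^3/\iota$ between $T_{1/2}/\iota$ and $T_2/\iota$ is the product of a marked sphere with an interval.

The circles $K_{C_j}$ and $K_{-C_j}$ are exchanged by $\iota$, together with their disjoint tubes. So $Y_L/\iota$ is obtained from $S^3/\iota$ by surgery on two simple closed curves, one on $T_{1/2}/\iota$ and one on $T_2/\iota$. These curves avoid the marked points. Each tube projects diffeomorphically, so the surgery framings still differ by $\pm1$ from those induced by the spheres.

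By fact (a), the surgeries reglue the two balls to the product region by Dehn twists which fix the marked points. Hence $(Y_L/\iota,K)$ is again a union of two trivial $2$-string tangles. Its double branched covering is $Y_L\cong L(5,2)$. By fact (b), $Y_L/\iota$ is $S^3$ and $K$ is the figure-eight knot.
\end{proof}

Theorem \ref{teo:intro} follows from Theorem \ref{teo:eight} and Lemma \ref{lem:product}.

\subsection{Complex structures on $Y\times F$}
The last ingredient is the universality of the figure-eight knot.

\begin{teo}[Hilden, Lozano and Montesinos \cite{HLM}]\label{teo:HLM}
Every closed orientable $3$-manifold is a finite covering of $S^3$ branched over the figure-eight knot.
\end{teo}

\begin{proof}[Proof of Theorem \ref{mainteo}]
Let $Z\to S^3$ be the thickening of Theorem \ref{teo:eight}, and let $K$ be its holomorphic figure-eight knot. By Theorem \ref{teo:HLM} there is a covering $Y\to S^3$ branched over $K$. By Lemma \ref{lem:cover}, $Y$ has a complex thickening $Z'$. By Lemma \ref{lem:product}, the complex manifold $\Lambda\backslash Z'$ is diffeomorphic to $Y\times F$.
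\end{proof}

Corollary \ref{cor:aspherical} follows, because the universal covering of $F$ is the contractible group $G$.

\begin{rem}
None of these fourfolds is K\"ahler. The hypersurface $K\times F$ is null-homologous in $S^3\times F$. Its pull-back by the surjective holomorphic map $\Lambda\backslash Z'\to\Lambda\backslash Z$ is therefore a non-zero effective divisor whose cohomology class vanishes.
\end{rem}

\begin{rem}\label{rem:circle}
Theorem \ref{mainteo} is false with $S^1$ in place of $F$. For instance, let $Y$ be the connected sum of two copies of $S^1\times S^2$. Then $Y\times S^1$ is parallelizable and has $b_1=3$, so a complex structure on it would give a minimal surface with $b_1=3$ and zero Euler characteristic. By the Enriques-Kodaira classification \cite{BHPV}, such a surface is a Kodaira surface or a properly elliptic surface all of whose reduced fibers are smooth. These surfaces are aspherical, while $\pi_2(Y)\neq0$.
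\end{rem}

\begin{rem}
The coordinate $z$ is untouched by all our gluing maps. If we delete it, the same proof gives a complex structure on $Y\times G_0$, invariant under the three-dimensional group $G_0$ of the maps $x\mapsto e^sx+x_0$ of $\mr^2$. This group is not unimodular and so has no lattice. The only role of $z$ is to restore unimodularity, and this is why our method gives a factor of dimension $5$ and not $3$.
\end{rem}

\end{document}
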